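\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\A{\mathcal A}\def\E{\mathcal E}\def\F{\mathbf F}\def\1{\mathbf 1}
\def\pa{\partial}\def\ep{\varepsilon}\def\z{\zeta}\def\om{\omega}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\large\bf Unbounded amplitudes of generic quasi-periodic solutions\\ for the focusing Nonlinear Schr\"odinger Equation}

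\bigskip
{\bf Abstract}
\end{center}
Finite-gap solutions of the focusing Nonlinear Schr\"odinger equation obey an explicit amplitude bound. We prove that a typical spatially quasi-periodic solution obeys none. Fix a Diophantine vector of two or more frequencies and a function $\lambda(t)=o(t)$. For a dense $G_\delta$ set of analytic (or smooth) initial data with these frequencies, small and large alike, the amplitude at a fixed point exceeds $\lambda(t)$ along a sequence of times tending to infinity. Moreover, each of these solutions comes arbitrarily close to every wave profile on every bounded interval.

\section{Introduction}

The focusing Nonlinear Schr\"odinger Equation (fNLS)
\begin{equation}\label{fNLS}
i\psi_t+\psi_{xx}+2|\psi|^2\psi=0,\qquad x\in\R,
\end{equation}
is the basic model for rogue waves, and its best understood multi-phase waves are the finite-gap solutions. Bertola and Tovbis \cite{BT} proved that a finite-gap solution with branchpoints $\alpha_0,\dots,\alpha_g$ in the upper half-plane satisfies the sharp estimate
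\begin{equation}\label{BT}
\sup_{x,t}|\psi(x,t)|\le\sum_{j=0}^g\Im\alpha_j ;
\end{equation}
see also Wright \cite{Wr}. This gives a criterion for the presence of rogue waves in such solutions \cite{BET}. Smooth periodic solutions are bounded too, by conservation of mass and energy.

A general quasi-periodic wave, however, is neither periodic nor finite-gap. Its conserved quantities are spatial averages, which do not control the amplitude, and even global existence (see \cite{DSS}) was established only recently, by Kotani, Wang, Xu and Zhang \cite{KWXZ}. Here we ask {\it how tall the rogue waves produced by a typical quasi-periodic initial condition are, and what shapes they have}.

The known results suggest tame behavior. Deift \cite{De} conjectured for the Korteweg--de Vries equation (KdV) that almost periodic data evolve almost periodically, and so stay bounded. For small analytic quasi-periodic data with Diophantine frequencies this is a theorem, both for KdV \cite{BDGL} and for the defocusing NLS \cite{FLLZ}. The counterexamples in \cite{CKV} and \cite{LP} have rough and limit-periodic data respectively. For the fNLS, the Akhmediev breather \cite{AK} is not almost periodic in time, but it is bounded. Peaks of any height occur in specially tuned multi-soliton and multi-breather solutions \cite{BLM,Chin,GMM}, each of which is again bounded. We know of no earlier example of an unbounded solution of \eqref{fNLS} with smooth quasi-periodic data. We prove that {\it such solutions are generic, that their peaks grow almost linearly in time, and that they take every shape}.

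\paragraph{Description of results.}
Let $\T^d=\R^d/2\pi\Z^d$ with $d\ge2$, and let $\om\in\R^d$ be Diophantine:
\begin{equation}\label{DC}
|k\cdot\om|\ge c_0|k|^{-\tau},\qquad k\in\Z^d\setminus\{0\},
\end{equation}
for some $c_0>0$, $\tau\ge1$. This holds for almost every $\om$, and for $\om=(1,\sqrt2)$. For $h>0$, let $\A_h$ be the Banach algebra of analytic functions $U:\T^d\to\C$ with finite norm $\|U\|_h=\sum_k|\widehat U_k|e^{h|k|}$. We denote by $\psi_U$ the solution of \eqref{fNLS} with
\[
\psi_U(x,0)=U(\om x).
\]

\begin{theorem}[Main Theorem]\label{main}
Let $X=\A_h$ or $X=C^\infty(\T^d)$, and let $\lambda$ be a positive function with $\lambda(t)/t\to0$ as $t\to+\infty$. For all $U$ in a dense $G_\delta$ subset of $X$ the following hold:
\begin{enumerate}
\item $\displaystyle\limsup_{t\to+\infty}\frac{|\psi_U(0,t)|}{\lambda(t)}=\infty$;
\item for every $\phi\in L^2_{\rm loc}(\R)$ there are times $t_n\to+\infty$ such that $\psi_U(\cdot,t_n)\to\phi$ in $L^2_{\rm loc}(\R)$.
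\end{enumerate}
\end{theorem}

There is no restriction on the size of the data. The data of the theorem accumulate at zero, where every analytic defocusing solution is almost periodic \cite{FLLZ}. They also accumulate at every finite-gap potential in $X$. Thus \eqref{BT} is destroyed by a generic, arbitrarily small perturbation with the same frequencies. The theorem is false for $d=1$. By the symmetry $\psi\mapsto\overline{\psi(x,-t)}$, it also holds for $t\to-\infty$.

\begin{remark}
Genericity is meant in the sense of Baire. We make no claim about almost every datum, nor about how often the large waves occur. Item 1 comes from an exactly linear lower bound valid in every open set of data, see Theorem \ref{linear}.
\end{remark}

The difficulty is that nothing is known about the long time behavior of the solution that we have to perturb. We first approximate the datum by one that has a single vertical spectral band inside one disc of the spectral plane, far from the origin. Outside of this disc the spectrum is left uncontrolled. The growth rate in time of the Bloch solutions over the disc is a subharmonic function. We show that it either fails to be harmonic, or is negative somewhere on the band. In both cases we can apply about $t$ Darboux transformations that preserve the frequencies and barely change the datum, while their effect at time $t$ is ours to choose. Their contributions to the amplitude add up as in \eqref{BT}.

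Several ingredients are classical. Homoclinic orbits were built by Darboux transformations at complex double points in \cite{EFM,LM}, and the addition of peak heights appears in \cite{Chin}. The factorization of rational dressing matrices follows \cite{TU}. The construction of the band combines a KAM iteration in the spirit of \cite{DS,El} with a local version of the slit mappings of \cite{MO}. Baire's theorem was used to produce unbounded Sobolev orbits by Hani \cite{Ha} and, for the integrable Szeg\H o equation, by G\'erard and Grellier \cite{GG}.

Section \ref{s-review} reviews the Lax pair and Darboux transformations. Section \ref{s-band} proves the alternative for the growth rate, and Section \ref{s-steer} uses it to construct the perturbations. Items 1 and 2 of the Main Theorem are proved in Sections \ref{s-max} and \ref{s-prof}. Appendix \ref{a-basic} collects standard facts, and Appendix \ref{a-tech} contains the proofs of two technical statements.

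\section{Lax pair and Darboux transformations: a brief review}\label{s-review}

The only recent result that we use is the following.

\begin{theorem}[{\cite[Section 1.2]{KWXZ}}]\label{gwp}
For data in the modulation space $M=M^5_{\infty,1}(\R)$, which satisfies $W^{7,\infty}\subset M\subset W^{5,\infty}$, equation \eqref{fNLS} has a classical solution in $C(\R;M)$. On bounded time intervals it depends continuously on the datum. It is unique among classical solutions with $\psi,\psi_x$ bounded on bounded time intervals. It is smooth if all derivatives of the datum are bounded.
\end{theorem}

Write $\pa=\om\cdot\nabla_\theta$, and let $\langle\cdot\rangle$ denote the mean over $\T^d$. We call $\Psi(\theta,t)=\psi_{U(\theta+\cdot)}(0,t)$ the {\it hull} of $U$. By Theorem \ref{gwp}, $\Psi(\theta+\om x,t)$ is the solution with datum $U(\theta+\om x)$, and $\Psi,\pa\Psi,\pa^2\Psi$ are continuous. Since $\pa_t|\Psi|^2=-2\pa\Im(\bar\Psi\pa\Psi)$, the mean $\langle|\Psi|^2\rangle$ is conserved.

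Equation \eqref{fNLS} is the compatibility condition of
\begin{equation}\label{lax}
f_x=A_\psi f,\quad f_t=Vf,\qquad
A_\psi=\begin{pmatrix}-iz&\psi\\-\bar\psi&iz\end{pmatrix},\quad
V=2zA_\psi+i\begin{pmatrix}|\psi|^2&\psi_x\\ \bar\psi_x&-|\psi|^2\end{pmatrix}.
\end{equation}
A matrix function $M(z)$ is called {\it symmetric} if $M(z)=\sigma_2\overline{M(\bar z)}\sigma_2$, where $\sigma_j$ are the Pauli matrices. The matrix $A_\psi$ is symmetric.

The {\it direction} of a vector $f\ne0$ is its class in $\C\mathbb P^1$. We use the distance $|\det(f,v)|/(|f||v|)$ between directions, and the coordinates
\[
s=\frac{|f_1|^2-|f_2|^2}{|f|^2},\qquad \nu=\frac{2f_1\bar f_2}{|f|^2},\qquad s^2+|\nu|^2=1 .
\]
The function $\nu$ is $2$-Lipschitz. For a solution of \eqref{lax} with $z=a+iy$, differentiation gives
\begin{align}
\pa_x\log|f|&=ys,&\pa_t\log|f|&=4ays-2y\Im(\psi\bar\nu),\label{logf}\\
\nu_x&=-2ia\nu-2ys\nu-2s\psi,& s_x&=2y|\nu|^2+2\Re(\psi\bar\nu).\label{nu}
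\end{align}

Let $f\neq0$ solve \eqref{lax} at $z=w$, where $\Im w>0$, and let $\Pi$ be the orthogonal projection onto $f$. The Darboux matrix $D(z)=z\1-w\Pi-\bar w(\1-\Pi)$ maps solutions of \eqref{lax} to solutions of the same system for a new fNLS solution $\tilde\psi$ (see \cite{MS,TU}). It is given by the first of the formulas
\begin{equation}\label{darb}
\tilde\psi=\psi+2(\Im w)\nu,\qquad|\tilde\psi|^2=|\psi|^2+2(\Im w)s_x ,
\end{equation}
and the second follows from \eqref{nu}. We call this operation a {\it step} with {\it pole} $w$. It is determined by $w$ and the direction of $f$ at one point. It also makes sense for the $x$-equation alone, with $\psi\in L^2$ on an interval.

The matrix $D$ is symmetric and $D(w)f=0$. Its determinant is $(z-w)(z-\bar w)$ and its singular values are $|z-w|$ and $|z-\bar w|$. For a chain of $m$ steps,
\begin{equation}\label{chain}
g=D_m\cdots D_1=z^m\1+g_1z^{m-1}+\cdots,\qquad\tilde\psi=\psi+2i(g_1)_{12}.
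\end{equation}
Since $(z-w)(z-\bar w)D^{-1}$ is $D$ with $\Pi$ replaced by $\1-\Pi$, a step is undone by a second step with the same pole and the orthogonal direction.

A {\it Bloch section} with exponent $\z\in\C$ is a continuous function $F:\T^d\times\R\to\C^2\setminus\{0\}$ such that, for every $\theta$, the function $F(\theta+\om x,t)e^{-i\z x}$ solves \eqref{lax} with potential $\Psi(\theta+\om x,t)$. A chain of steps made with Bloch sections produces a new function $\tilde\Psi$ on $\T^d\times\R$. By \eqref{nu} and \eqref{darb}, $\tilde\Psi$ and $\pa\tilde\Psi$ are bounded on bounded time intervals. So by uniqueness, {\it if $\tilde U=\tilde\Psi(\cdot,0)$ lies in $\A_h$, then $\tilde\Psi$ is the hull of $\tilde U$}.

\section{Growth of Bloch solutions near a spectral band}\label{s-band}

The next proposition is proved in Appendix \ref{a-tech}. It provides a dense set of data whose spectral problem is equivalent, over one disc, to that of a plane wave of amplitude $b$.

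\begin{proposition}\label{band}
Let $U_0$ be a trigonometric polynomial and $0<\ep<1/10$. There exist $U\in\A_h$ with $\|U-U_0\|_h<\ep$, numbers $\xi\in\R$ and $b\in(0,\ep)$, and holomorphic functions $\eta(z)\in\C$ and $B(z)\in SL_2(\A_h)$ in the disc $|z-\xi|<2$, such that $\eta$ is real on $\R$, $|\eta(z)-(z-\xi)|<\ep$, and
\begin{equation}\label{red}
\pa B=A_UB-B\Lambda,\qquad\Lambda=\begin{pmatrix}-i\eta&b\\-b&i\eta\end{pmatrix}.
\end{equation}
\end{proposition}

Fix such a $U$, with hull $\Psi$. In $|z-\xi|<3/2$ we have $|\eta'-1|\le2\ep$. So $\eta$ is univalent there and preserves the sign of the imaginary part. On the connected domain
\[
\Sigma=\{|\z|<1\}\setminus\{\z\in\R:|\z|\ge b\}
\]
define $z=z(\z)=a+iy$ by $\eta(z)=i\sqrt{b^2-\z^2}$, with the principal root. Then $z(-\z)=z(\z)$ and $y>0$. The interval $(-b,b)$ covers the upper half of the band twice, and $\z=0$ is the branchpoint.

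The vector $(\eta+\z,-ib)^t$ is an eigenvector of $\Lambda$ with eigenvalue $-i\z$. Hence the solution $F(\z,\theta,t)$ of
\[
F_t=VF,\qquad F|_{t=0}=B(z,\theta)\,(\eta+\z,-ib)^t
\]
is a Bloch section with exponent $\z$. It is holomorphic in $\z\in\Sigma$ and, since $V$ is traceless,
\begin{equation}\label{det}
\det\big(F(\z),F(-\z)\big)=-2ib\z .
\end{equation}
We measure its growth by the subharmonic functions of $\z$
\[
u_t(\z,\theta)=\frac1t\log|F(\z,\theta,t)|-4\xi\Im\z .
\]

\begin{lemma}\label{alt}
Let $\ep$ be small enough in terms of $\|U_0\|_h$. For large $t$ there are sets $\mathcal G_t\subset\T^d$ of normalized measure at least $1/2$ with the following property. If $t_n\to\infty$ and $\theta_n\in\mathcal G_{t_n}$, then a subsequence of $u_{t_n}(\cdot,\theta_n)$ converges in $L^1(\Sigma)$ to a subharmonic function $u$, and there is $\z_*\in\Sigma\setminus\{0\}$ such that either
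\begin{enumerate}
\item[\rm(I)] $u$ is not harmonic in any neighborhood of $\z_*$, or
\item[\rm(II)] $\z_*\in(-b,b)$ and $u(\z_*)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $\|U_0\|_h$. Integrate \eqref{logf} along the segment from $(4\xi t,0)$ to $(0,t)$ in the $(x,t)$ plane. As $|F|$ is bounded above and below at time zero, we get, uniformly in $\z$ and $\theta$,
\begin{equation}\label{ray}
u_t(\z,\theta)=\frac1t\int_0^t\big[4(a-\xi)ys-2y\Im(\Psi\bar\nu)\big]dt'+O(1/t).
\end{equation}
Here $s,\nu$ are the coordinates of $F(\z)$, and the integrand is evaluated at $(\theta+4\xi(t-t')\om,t')$. Conservation of mass gives $\langle\sup_\Sigma|u_t|\rangle\le C$ for large $t$.

Let $R$ be the union of the four closed discs of radius $1/10$ centered at $(\pm1\pm i)/2$, and let $\varsigma=\operatorname{sgn}\Im\z$. On $R$ we have $z-\xi=\varsigma\z+O(\ep)$. The first identity in \eqref{logf} reads $ys=\Im\z+\pa\log|F|$, so $y\langle s\rangle=\Im\z$ {\it at all times}. Therefore, on $R$,
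\[
\langle1-\varsigma s\rangle\le C\ep,\qquad\langle|\nu|^2\rangle\le2\langle1-\varsigma s\rangle\le C\ep .
\]
Put $u^0(\z)=4\Re\z\,|\Im\z|$. By \eqref{ray} and the Cauchy--Schwarz inequality, $\langle|u_t-u^0|\rangle\le C\sqrt\ep$ on $R$ for large $t$. By Chebyshev's inequality, with a larger $C$, the conditions
\begin{equation}\label{good}
\sup_\Sigma|u_t|\le C,\qquad\int_R|u_t-u^0|\le C\sqrt\ep,\qquad\int_R\big(1-\varsigma s(\z,\theta,t)\big)\le C\ep
\end{equation}
hold for all $\theta$ in a set $\mathcal G_t$ of measure at least $1/2$. The integrals are taken with respect to area.

By Proposition \ref{sub}, a subsequence of $u_n=u_{t_n}(\cdot,\theta_n)$ converges to a bounded subharmonic function $u$. Suppose that (I) and (II) fail for every $\z_*$. Then $u$ is harmonic in $\Sigma$, since the point $0$ is removable.

We claim that $u$ is odd. By \eqref{det}, the harmonic function $u(\z)+u(-\z)$ is nonnegative. By \eqref{good}, on a subset of $R$ of at least half its area, $\varsigma s\ge1/2$ holds at both $\z$ and $-\z$. On this subset the directions of $F(\pm\z,\theta_n,t_n)$ are at distance at least $1/2$, so that $u_n(\z)+u_n(-\z)\le t_n^{-1}\log|4b\z|\le0$. Hence $u(\z)+u(-\z)$ cannot have a positive minimum on $R$. By the minimum principle it vanishes identically.

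Since (II) fails and $u$ is odd, $u=0$ on $(-b,b)$. The harmonic function $u(\z)+u(\bar\z)$ then vanishes on $(-b,b)$ together with its normal derivative, so it vanishes in $\Sigma$. But $u^0(\bar\z)=u^0(\z)$. Thus $2u^0(\z)=(u^0-u)(\z)+(u^0-u)(\bar\z)$, and \eqref{good} gives $\int_R|u^0|\le C\sqrt\ep$. This is false for small $\ep$.
\end{proof}

\begin{remark}
For the plane wave itself, $u=2\z\sqrt{b^2-\z^2}$ on $(-b,b)$, so case (II) is the modulational instability. We do not know whether case (I) occurs, and we shall not need to exclude it.
\end{remark}

\section{Darboux transformations with prescribed directions}\label{s-steer}

From now on $t_n$ are the denominators of the continued fraction convergents of $\alpha=\om_2/\om_1$, so that
\begin{equation}\label{cf}
\operatorname{dist}(m\alpha,\Z)\ge\frac1{2t_n}\qquad\text{for }0<|m|<t_n .
\end{equation}
Take any $\theta_n\in\mathcal G_{t_n}$ and pass to the subsequence of Lemma \ref{alt}. Put
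\[
w_*=z(\z_*),\qquad\beta=\Im w_*,\qquad\Delta_\rho=\{|z-w_*|<\rho\}.
\]
Since $\z_*\ne0$, we can fix $0<r<\min(\beta,1)/4$ so that $z(\z)$ has a nonvanishing holomorphic inverse $\z(z)$ in $\Delta_{4r}$, with $\z(w_*)=\z_*$. The matrix
\[
\F=(F_+,F_-),\qquad F_\pm(z,\theta,t)=F(\pm\z(z),\theta,t),
\]
is holomorphic and invertible in $\Delta_{4r}$. The following criterion shows when a chain, however long, changes the datum only slightly.

\begin{lemma}\label{small}
There are $\delta_0,C_0>0$ with the following property. Let $g$ be the matrix \eqref{chain} of a chain of $2m$ steps made with Bloch sections. Let $q$ be a monic polynomial of degree $m$ with zeroes in $\Delta_{2r}$. Let $\mathcal J(z)$ be a matrix over $\A_h$, holomorphic in $2r<|z-w_*|<3r$, with $\|\mathcal J-\1\|_h\le\delta\le\delta_0$. Suppose that, at $t=0$ and for each $\theta$, the matrix $g\F\mathcal J/q$ extends holomorphically to $\Delta_{3r}$. Then $\tilde U\in\A_h$ and $\|\tilde U-U\|_h\le C_0\delta$.
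\end{lemma}

\begin{proof}
At $t=0$ put $J=\F\mathcal J\F^{-1}$, and extend it to the mirror annulus by symmetry. Then $J-\1=O(\delta)$ in $\A_h$. For each $\theta$ the symmetric matrix $G=g/\big(q(z)\overline{q(\bar z)}\big)$ solves the Riemann--Hilbert Problem (RHP) of Proposition \ref{rhp}. By uniqueness it is the solution constructed there. By \eqref{chain}, $\tilde U-U=2i(G_1)_{12}=O(\delta)$ in $\A_h$.
\end{proof}

\begin{theorem}\label{steer}
Let $0<\rho\le r/100$ and $\ell>0$. There is $\kappa>0$ such that, for all large $n$ and all $1\le N\le\kappa t_n$, there is a chain of $N$ {\rm preliminary} steps with poles in $\Delta_\rho$ having the following property.

Let $\theta^*=\theta_n+\om x^*$ with $0\le x^*\le\ell$, and let $v_1,\dots,v_N$ be any directions. Then the chain can be continued by $N$ {\rm free} steps with poles in $\Delta_\rho$, whose directions at $(\theta^*,t_n)$ are within $\rho$ of $v_1,\dots,v_N$, in such a way that:
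\begin{enumerate}
\item if $N\rho\le c_1$, the resulting datum satisfies $\|\tilde U-U\|_h\le C_1N\rho+o(1)$;
\item if $N=\lfloor\kappa t_n\rfloor$, then after at most $N/5$ further steps with poles in $\Delta_{2r}$, the resulting datum satisfies $\|\tilde U-U\|_h=o(1)$.
\end{enumerate}
All steps are made with Bloch sections. The constants $c_1,C_1>0$ do not depend on $\rho,\ell,N$, and $o(1)\to0$ as $n\to\infty$, uniformly in $x^*$ and $v_j$.
\end{theorem}

\begin{proof}
A {\it step of type $\pm$} at $w\in\Delta_{2r}$ is the step made with $F_\pm(w)$. After it, we replace $\F$ by $D\F$ and divide the column $DF_\pm$ by $z-w$. The new matrix is holomorphic in $\Delta_{4r}$. It is invertible, because its determinant has been multiplied by $z-\bar w$. Its columns are Bloch sections for the new solution, with the same exponents $\pm\z(z)$, so such steps can be iterated. If $q_\pm$ is the monic polynomial whose zeroes are the poles of type $\pm$, the outcome is
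\begin{equation}\label{newF}
g\,\F\operatorname{diag}(1/q_+,1/q_-).
\end{equation}
Note also that, by \eqref{logf}, replacing $\theta_n$ by $\theta^*$ changes $u_{t_n}$ by $O(\ell/t_n)$. Below, $c$ and $C$ are independent of $n$, $N$ and $\kappa$.

\medskip\noindent{\it Case (I): the directions.}
The preliminary chain consists of $N$ steps of type $-$ at $w_*$. The free steps will be of type $+$.

Since $u(\z(z))$ is not harmonic in $\Delta_\rho$, there is a real $\chi\in C_c^\infty(\Delta_\rho)$ with $\int u(\z(z))\nabla^2\chi=2$. Thus, for large $n$,
\begin{equation}\label{mass}
\int_{\Delta_\rho}\log|F_+(z,\theta^*,t_n)|\,\nabla^2\chi\ \ge\ t_n .
\end{equation}
A step of either type at $w\in\Delta_\rho$ changes $\log|F_+|$ by at most $\big|\log|z-w|\big|+\big|\log|z-\bar w|\big|$. So it changes the integral in \eqref{mass} by at most $C$. For small $\kappa$ the integral stays above $t_n/2$ during the first $2N$ steps.

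Suppose that at some stage the direction of the current $F_+(z,\theta^*,t_n)$ is at distance at least $\rho$ from a unit vector $v$, for all $z\in\Delta_\rho$. Then $\log|\det(v,F_+)|$ is harmonic in $\Delta_\rho$ and differs from $\log|F_+|$ by at most $|\log\rho|$. The integral is then at most $C$, which is impossible for large $n$. Hence we can successively choose poles $w_1,\dots,w_N\in\Delta_\rho$ at which the current $F_+$ has the required direction.

\medskip\noindent{\it Case (I): the datum.}
By \eqref{newF}, we may use Lemma \ref{small} with $q=q_+$ and $\mathcal J=\operatorname{diag}(1,H)$, where
\[
H=\frac{q_+}{q_-}=\prod_{j=1}^N\Big(1-\frac{w_j-w_*}{z-w_*}\Big),\qquad|\log H|\le\frac{2N\rho}r\quad\text{for }|z-w_*|\ge r .
\]
This proves item 1.

For item 2, let $N'=\lfloor N/10\rfloor$, and let $T$ be the expansion of $1/H$ in powers of $(z-w_*)^{-1}$, truncated after the power $N'$. By Cauchy's estimates, for $|z-w_*|\ge2r$,
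\[
|HT-1|\le e^{4N\rho/r}2^{-N'}\le2e^{-N/50}.
\]
Hence, for large $N$, $T=\tilde q(z)/(z-w_*)^{N'}$, where $\tilde q$ is monic of degree $N'$ and has all its zeroes in $\Delta_{2r}$. Append steps of type $+$ at these zeroes and $N'$ steps of type $-$ at $w_*$. This replaces $H$ by $HT$, and Lemma \ref{small} gives item 2.

\medskip\noindent{\it Case (II): the poles.}
By Proposition \ref{sub} there is an interval $I_*\subset\z(\Delta_\rho)\cap(-b,b)$ around $\z_*$ such that, for large $n$,
\begin{equation}\label{decay}
|F(\z,\theta^*,t_n)|\le e^{-ct_n},\qquad\z\in I_* .
\end{equation}
Consider the numbers $\frac12\om_1(l+m\alpha)$ with $l\in\Z$ and $1\le m\le C\kappa t_n$. For a suitable $C$ and large $n$, at least $\kappa t_n$ of them lie in $I_*$, by the equidistribution of $m\alpha$ modulo $1$. If $C\kappa<1$, they are $|\om_1|/(4t_n)$-separated by \eqref{cf}. Choose $N$ of them, $\z_1<\dots<\z_N$, and put $w_j=z(\z_j)$. Then
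\[
2\z_j=k_j\cdot\om,\quad k_j\in\Z^d,\quad|k_j|\le C\kappa t_n,\qquad|w_i-w_j|\ge\frac{|i-j|}{Ct_n}.
\]
Let $q=\prod_j(z-w_j)$. Using $(j-1)!\,(N-j)!\ge\big((N-1)/2e\big)^{N-1}$ and $N\le\kappa t_n$, we find
\begin{equation}\label{qprime}
|q'(w_j)|\ge\Big(\frac{N-1}{Ct_n}\Big)^{N-1}\ge e^{-C\sqrt\kappa\,t_n}.
\end{equation}

The preliminary chain consists of steps of type $-$ at $w_1,\dots,w_N$. Let $(\hat F_+,\hat F_-)$ be the resulting matrix \eqref{newF}. Let $g^{(j)}$ be the product of the first $j$ free Darboux matrices. The $j$-th free step has pole $w_j$ and is made with
\begin{equation}\label{res}
M_++\gamma_je^{ik_j\cdot(\theta-\theta^*)}M_-,\qquad M_\pm=g^{(j-1)}(w_j)\hat F_\pm(w_j),
\end{equation}
where $\gamma_j\in\C$ is a constant. As the $w_j$ are distinct, $M_+$ and $M_-$ are linearly independent. As $k_j\cdot\om=2\z_j$, the vector \eqref{res} is a Bloch section with exponent $\z_j$.

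\medskip\noindent{\it Case (II): the directions and the datum.}
At the point $(\theta^*,t_n)$, \eqref{decay} and \eqref{det} give
\[
|M_+|\le C^Ne^{-ct_n},\qquad|\det(M_+,M_-)|\ge C^{-N}\prod_{i<j}|w_j-w_i|\ge C^{-N}|q'(w_j)| .
\]
Choose a unit vector $v$ whose direction is within $\rho$ of $v_j$ and at distance at least $\rho/2$ from that of $M_-$. Set $\gamma_j=-\det(v,M_+)/\det(v,M_-)$. Then \eqref{res} has direction $v$ at $(\theta^*,t_n)$, and
\[
|\gamma_j|\le\frac{2|M_+|}{\rho|M_-|}\le\frac{2|M_+|^2}{\rho|\det(M_+,M_-)|}\le e^{(C\sqrt\kappa-2c)t_n}.
\]
Let $P(z,\theta)$ be the polynomial in $z$ of degree less than $N$ with $P(w_j,\theta)=\gamma_je^{ik_j\cdot(\theta-\theta^*)}$. For the matrix $g$ of the whole chain,
\[
\frac{g\F\mathcal J}q=\Big(\frac{g^{(N)}(\hat F_++P\hat F_-)}q,\ g^{(N)}\hat F_-\Big),\qquad\text{where }\ \mathcal J=\begin{pmatrix}1&0\\P/q&1\end{pmatrix}.
\]
This matrix is holomorphic in $\Delta_{3r}$, since the $j$-th free Darboux matrix annihilates \eqref{res} at $z=w_j$. For $|z-w_*|\ge2r$, Lagrange's formula and \eqref{qprime} give
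\[
\|P/q\|_h\le\sum_{j=1}^N\frac{|\gamma_j|e^{h|k_j|}}{r|q'(w_j)|}\le e^{(C\sqrt\kappa-2c)t_n}.
\]
For small $\kappa$ this tends to zero. Lemma \ref{small} yields both items, with no further steps.
\end{proof}

\section{Maximum of $|\psi|$}\label{s-max}

Let $\mathcal O\subset\A_h$ be open and nonempty. It contains a trigonometric polynomial, and hence a datum $U$ to which Sections \ref{s-band} and \ref{s-steer} apply. Translations act isometrically and continuously on $\A_h$. So there are $\delta>0$ and an open ball $\mathcal V\subset\T^d$ around $0$ such that
\begin{equation}\label{nbhd}
\tilde U(\theta+\cdot)\in\mathcal O\qquad\text{whenever }\theta\in\mathcal V\text{ and }\|\tilde U-U\|_h<\delta .
\end{equation}

\begin{theorem}\label{linear}
For every nonempty open set $\mathcal O\subset\A_h$ there are $c>0$, times $t_n\to+\infty$ and data $U_n\in\mathcal O$ such that $|\psi_{U_n}(0,t_n)|\ge c\,t_n$.
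\end{theorem}

\begin{proof}
The flow $\theta\mapsto\theta+\om x$ is minimal. Hence there is $\ell$ such that, for each $n$, some point $\theta^*=\theta_n+\om x^*$ with $0\le x^*\le\ell$ lies in $\mathcal V$. Apply item 2 of Theorem \ref{steer} with $\rho=r/100$ and $N=\lfloor\kappa t_n\rfloor$.

We follow the value of the solution at $(\theta^*,t_n)$. Choose $\vartheta$ so that after the preliminary steps this value is a nonnegative multiple of $e^{i\vartheta}$. Let every $v_j$ be the direction with $\nu=e^{i\vartheta}$. By \eqref{darb}, each free step increases the component of the value along $e^{i\vartheta}$ by at least $2(\beta-\rho)(1-2\rho)\ge\beta$. Each further step changes the value by at most $2(\beta+2r)\le3\beta$. Therefore
\[
|\tilde\Psi(\theta^*,t_n)|\ge\beta N-\tfrac35\beta N=\tfrac25\beta\lfloor\kappa t_n\rfloor .
\]
Put $U_n=\tilde U(\theta^*+\cdot)$. Then $\psi_{U_n}(0,t_n)=\tilde\Psi(\theta^*,t_n)$, and $U_n\in\mathcal O$ for large $n$ by \eqref{nbhd}.
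\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, item 1]
For each positive integer $m$, the set of $U\in X$ such that $|\psi_U(0,t)|>m\lambda(t)$ for some $t>m$ is open by Theorem \ref{gwp}. For $X=\A_h$ it is dense by Theorem \ref{linear}. It is also dense for $X=C^\infty(\T^d)$, since every nonempty open subset of $C^\infty(\T^d)$ contains a nonempty open subset of $\A_1$. Intersect over $m$ and apply Baire's theorem.
\end{proof}

\section{Profiles of $\psi$}\label{s-prof}

We now use the free steps to shape the solution on an interval $I=[-L,L]$. The following lemma is proved in Appendix \ref{a-tech}.

\begin{lemma}\label{control}
Let $\Im w>0$, let $\mathcal K\subset L^2(I)$ be compact, and let $\mathcal B\subset L^2(I)$ be open and nonempty. There are $N\ge1$ and $\rho>0$ such that for each $\phi\in\mathcal K$ one can find directions $v_1,\dots,v_N$ with the following property. Every chain of $N$ steps with poles within $\rho$ of $w$, and with directions at $x=0$ within $\rho$ of $v_1,\dots,v_N$, takes $\phi$ into $\mathcal B$.
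\end{lemma}

To apply it we need a compact set, {\it independent of $N$ and $n$}, that contains the solution after the preliminary steps. It will come from a conserved density.

Let $\|\cdot\|_0$ be the norm $\|\cdot\|_h$ with $h=0$, and put $y_0=4+2\|U\|_0$. Given a potential $\psi$ and nonzero solutions $f_a$ of $f_x=A_\psi f$ at $z=a+iy_0$, depending continuously on $a\in\R$, define
\[
\E=|\psi|^2+\int_\R(1-s_a)(1+|a|)^{1/2}da ,
\]
where $s_a$ is the coordinate $s$ of $f_a$. Under a step we replace $f_a$ by $Df_a$.

\begin{lemma}\label{dens}
\begin{enumerate}
\item For the hull $\Psi$ of $U$, the $f_a$ can be chosen so that $\E$ is a function of $(\theta,t)$ whose mean $\langle\E\rangle$ is finite and independent of $t$.
\item A step whose pole satisfies $|w-\xi|<2$ changes the integral of $\E$ over any $x$-interval by at most a constant $C_2=C_2(\xi,y_0)$.
\item Let $I'=[-L-1,L+1]$ and $M>0$. The restrictions to $I$ of all potentials with $\int_{I'}\E\,dx\le M$ lie in a compact subset of $L^2(I)$.
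\end{enumerate}
\end{lemma}

\begin{proof}
1. At $t=0$ the ratio $m=f_2/f_1$ must solve $\pa m=2izm-\bar U-Um^2$, that is,
\[
m=-(\pa-2iz)^{-1}(\bar U+Um^2).
\]
In the norm $\|\cdot\|_0$ the operator $(\pa-2iz)^{-1}$ is bounded by $1/(2y_0)$. So the right hand side is a contraction of the unit ball, and its fixed point obeys $\|m\|_0\le2\|(\pa-2iz)^{-1}\bar U\|_0$. Since $2|z|\le|k\cdot\om-2z|\,(1+|k\cdot\om|)$, we get $\|m\|_0\le C/|z|$.

Solve $F_t=VF$ with $F|_{t=0}=(1,m)^t$, and put $\mu=-iz+Um$. Then
\[
f_a=F(\theta+\om x,t)\exp\int_0^x\mu(\theta+\om x')dx'
\]
solves \eqref{lax}. By \eqref{logf}, $y_0\langle s_a\rangle=\Re\langle\mu\rangle$ does not depend on $t$. At $t=0$ we have $1-s_a\le2|m|^2\le C/|z|^2$. Together with conservation of mass, this proves item 1.

2. By \eqref{darb}, the integral of $|\psi|^2$ changes by at most $4\Im w$. By \eqref{logf}, $y_0\int s_a\,dx$ changes by the increment of $\log(|Df_a|/|f_a|)$ over the interval. In absolute value this is at most $\log\big(|z-\bar w|/|z-w|\big)\le C/(1+a^2)$, which is integrable against $(1+|a|)^{1/2}$.

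3. By \eqref{nu}, $\psi=(1-s_a)\psi-y_0s_a\nu_a-\frac12e^{-2iax}(e^{2iax}\nu_a)_x$. Take a smooth cutoff $\chi$ supported inside $I'$ and equal to $1$ on $I$. Multiply by $\chi e^{2iax}$ and integrate by parts. Since $(1-s_a)^2$ and $|\nu_a|^2$ are at most $2(1-s_a)$,
\[
\Big|\int\chi\psi\,e^{2iax}dx\Big|^2\le C(1+M)\int_{I'}(1-s_a)\,dx .
\]
Thus $\chi\psi$ is bounded in $H^{1/4}(\R)$, and Rellich's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, item 2]
The space $L^2_{\rm loc}(\R)$ has a countable base of sets $\{\phi:\phi|_I\in\mathcal B\}$, with $\mathcal B$ open in $L^2(I)$ and nonempty. As in the proof of item 1, it suffices to show that every nonempty open set $\mathcal O\subset\A_h$ contains data whose solutions enter a given set of this kind at arbitrarily late times. Let $U,\mathcal V,\delta$ be as in \eqref{nbhd}, and let $|\mathcal V|$ be the normalized measure of $\mathcal V$. We make our choices in the following order.

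Put $\E_0=1+\langle\E\rangle$. By the maximal ergodic inequality, for all $\theta$ outside of a set of measure at most $1/4$,
\begin{equation}\label{maxi}
\int_0^\ell\E(\theta+\om x,t_n)\,dx\le4\E_0\ell\qquad\text{for all }\ell>0 .
\end{equation}
Choose $\theta_n\in\mathcal G_{t_n}$ satisfying \eqref{maxi}. Section \ref{s-steer} then provides a subsequence and the numbers $w_*,r,c_1,C_1$.

Let $\mathcal K$ be the compact set of Lemma \ref{dens} for $M=10|I'|\E_0/|\mathcal V|$. Take $N$ and $\rho$ from Lemma \ref{control} with $w=w_*$. Decrease $\rho$ so that $\rho\le r/100$, $N\rho\le c_1$ and $C_1N\rho<\delta$.

Next take $\ell$ so large that $C_2N\le\E_0\ell$ and that, for every $n$, the set
\[
S_n=\{x\in[L+1,\ell-L-1]:\ \theta_n+\om x\in\mathcal V\}
\]
has length at least $|\mathcal V|\ell/2$. This is possible by unique ergodicity. Finally, let $n$ be large and apply Theorem \ref{steer}.

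After the preliminary steps, the integral in \eqref{maxi} at $\theta=\theta_n$ is at most $5\E_0\ell$. Averaging over $S_n$, we find $x^*\in S_n$ such that the integral of the new density over $x^*+I'$ is at most $M$. Let $\theta^*=\theta_n+\om x^*\in\mathcal V$. At this stage the solution at $(\theta^*+\om x,t_n)$, as a function of $x\in I$, belongs to $\mathcal K$.

Make the free steps with the directions given by Lemma \ref{control}. Then the solution with datum $\tilde U(\theta^*+\cdot)$, restricted to $I$, lies in $\mathcal B$ at time $t_n$. For large $n$ this datum belongs to $\mathcal O$, by item 1 of Theorem \ref{steer} and \eqref{nbhd}.
\end{proof}

\appendix
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\section{Some standard facts from analysis}\label{a-basic}

\begin{proposition}[{\cite[Theorem 4.1.9]{Ho}}]\label{sub}
A uniformly bounded sequence of subharmonic functions $u_n$ on a bounded domain has a subsequence converging in $L^1$ to a subharmonic function $u$. Along this subsequence, $\limsup_n\sup_Ku_n\le\sup_Ku$ for every compact subset $K$.
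\end{proposition}

\begin{proposition}[Stechkin \cite{St}]\label{near}
Let $\mathcal C$ be a nonempty closed subset of a Hilbert space. Then the points that have a nearest point in $\mathcal C$ are dense.
\end{proposition}

We also need the small norm theorem for RHPs with parameters. Let $\mathfrak A$ be one of the algebras $\A_h$ or $H^1(I)$. Let $\mathcal N$ be either a round annulus centered on $\R$, or the union of a round annulus with closure in the upper half-plane and its mirror image. Let $\mathcal D_{\rm in}$ be $\mathcal N$ with its holes filled, and let $\mathcal D_{\rm out}$ be the complement of the holes in $\bar\C$.

\begin{proposition}\label{rhp}
Let $J(z)$ be a symmetric matrix over $\mathfrak A$, holomorphic in $\mathcal N$, with $\delta=\sup\|J-\1\|$ sufficiently small. There is a symmetric holomorphic $G:\mathcal D_{\rm out}\to GL_2(\mathfrak A)$, with $G=\1+G_1/z+\cdots$ at infinity, such that $GJ$ extends to a holomorphic $G^{\rm in}:\mathcal D_{\rm in}\to GL_2(\mathfrak A)$. Moreover,
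\[
G_1=-\frac1{2\pi i}\oint(J-\1)\,dz+O(\delta^2),
\]
where the contour goes once around each hole. If $\det J=1$, then $\det G=1$. For each fixed $\theta$ (or $x$), $G$ is the only holomorphic matrix in $\mathcal D_{\rm out}$ with $G(\infty)=\1$ for which $GJ$ extends holomorphically to $\mathcal D_{\rm in}$.
\end{proposition}

\begin{proof}
On bounded holomorphic functions in $\mathcal N$, let $\mathcal P$ be the Cauchy projection onto those that extend to $\mathcal D_{\rm out}$ and vanish at infinity. It is a bounded operator. Solve $G=\1-\mathcal P\big(G(J-\1)\big)$ by the Neumann series. Then $GJ$ extends to $\mathcal D_{\rm in}$, both $G$ and $G^{\rm in}$ are $\1+O(\delta)$, and $G_1$ is as stated. If $\tilde G$ is another solution, then $\tilde GG^{-1}$ extends to $\bar\C$ and so equals $\1$. The symmetry follows from uniqueness, and the statement on $\det G$ from Liouville's theorem.
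\end{proof}

\section{Technical results}\label{a-tech}

\begin{proof}[Proof of Proposition \ref{band}]
We first diagonalize the spectral problem over a disc, and then open the band.

\medskip\noindent{\it Conjugation.}
Choose $k_0\in\Z^d$ so that $\xi=-k_0\cdot\om$ is large. For $4\le r\le5$ we use the submultiplicative norms
\[
\|M\|_{[r]}=\sum_ke^{(h+r)|k|}\sup_{|z-\xi|<r}|\widehat M_k(z)| .
\]
Consider triples $(U,B,p)$, where $B(z,\theta)$ is symmetric with $\det B=1$, the scalar $p(z)$ is real on $\R$, and both are holomorphic in $z$. The {\it error} of a triple is the traceless symmetric matrix
\[
E=B^{-1}(A_UB-\pa B)+ip\sigma_3 .
\]
Let $\mathcal LY=\pa Y+ip[\sigma_3,Y]$. Suppose that $Y$ is traceless and symmetric, and that
\begin{equation}\label{hom}
\mathcal LY=E-\langle E_{11}\rangle\sigma_3 .
\end{equation}
As $\mathcal L$ is a derivation, $e^{-Y}\mathcal Le^Y=\int_0^1e^{-tY}(\mathcal LY)e^{tY}dt$. Hence the triple $(U,Be^Y,p+i\langle E_{11}\rangle)$ has the error
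\begin{equation}\label{quad}
e^{-Y}Ee^Y-E-\int_0^1\big(e^{-tY}(\mathcal LY)e^{tY}-\mathcal LY\big)dt=O(\|Y\|\,\|E\|)
\end{equation}
when $\|Y\|\le1$. The implied constant does not depend on $\xi$.

Start from $(U_0,\1,z)$, whose error is off-diagonal with $E_{12}=U_0$. Since $U_0$ has finitely many harmonics, \eqref{hom} has a solution with $\|Y\|_{[5]}=O(1/\xi)$. We obtain a triple with $p=z$ and $\|B-\1\|_{[5]}+\|E\|_{[5]}=O(1/\xi)$.

\medskip\noindent{\it Iteration.}
Assume that $\|B-\1\|_{[r]}\le1/10$, that $|p'-1|\le1/10$ in $|z-\xi|<r$, and that $e=\|E\|_{[r]}$ is small. Let $\mathcal S$ be the set of those $k$ for which $k\cdot\om+2p(z)$ has a zero $z_k$ in this disc. Such a zero is unique.

We remove these resonances by changing the potential. Adding $W=\sum_{k\in\mathcal S}W_ke^{ik\cdot\theta}$ to $U$ adds $WB_{22}^2+\bar WB_{12}^2$ to $E_{12}$. The real-linear map
\[
W\mapsto\sum_{k\in\mathcal S}\big(WB_{22}^2+\bar WB_{12}^2\big)^\wedge_k(z_k)\,e^{ik\cdot\theta}
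\]
differs from the identity by less than $1/4$ in the norm of $\A_{h+r}$. So there is $W$ with $\|W\|_{h+r}\le2e$ for which the new error, still denoted by $E$, satisfies $\|E\|_{[r]}\le Ce$ and
\[
(E_{12})^\wedge_k(z_k)=0\qquad\text{for all }k\in\mathcal S.
\]

Now solve \eqref{hom} by
\[
(Y_{12})^\wedge_k=\frac{(E_{12})^\wedge_k}{i(k\cdot\om+2p)},\qquad(Y_{11})^\wedge_k=\frac{(E_{11})^\wedge_k}{ik\cdot\om}\quad(k\ne0),\qquad\langle Y_{11}\rangle=0 ,
\]
the other entries being fixed by symmetry. Let $|z-\xi|<r-\delta$.
\begin{itemize}
\item If $k\notin\mathcal S$, then $|k\cdot\om+2p(z)|\ge\delta$, because the image under $p$ of the $\delta$-disc around $z$ contains the disc of radius $\frac9{10}\delta$ around $p(z)$.
\item If $k\in\mathcal S$, then $|k\cdot\om+2p(z)|\ge|z-z_k|$ and the numerator vanishes at $z_k$. By Cauchy's estimate the division costs a factor $C/\delta$.
\item For $Y_{11}$, condition \eqref{DC} gives $e^{-\delta|k|}/|k\cdot\om|\le C\delta^{-\tau}$.
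\end{itemize}
Thus $\|Y\|_{[r-\delta]}\le C\delta^{-\tau}e$. By \eqref{quad}, the next error has norm at most $C\delta^{-\tau}e^2$. The derivative $p'$ changes by at most $Ce/\delta$.

Iterate from $r=5$ with $\delta_j=2^{-j}$, $j\ge1$. The errors obey $e_{j+1}\le C2^{\tau j}e_j^2$ and $e_1=O(1/\xi)$. For large $\xi$ this gives $\sum_j2^{\tau j}e_j=O(1/\xi)$, so the assumptions persist. The triples converge to a triple $(U_1,B_1,p)$ with zero error in $|z-\xi|<4$, and both $\|U_1-U_0\|_h$ and $p(z)-z$ are $O(1/\xi)$. With $p_1=p-\xi$ and $Z=B_1e^{i(k_0\cdot\theta)\sigma_3}$ we get
\begin{equation}\label{diag}
\pa Z=A_{U_1}Z+ip_1Z\sigma_3 .
\end{equation}
We now fix $\xi$ so large that the two $O(1/\xi)$ terms are less than $\ep/2$.

\medskip\noindent{\it Opening the band.}
Let $\mathcal N=\{2<|z-\xi|<3\}$. The space of bounded holomorphic functions in $\mathcal N$ that are real on $\R$ splits as $H_{\rm in}\oplus H_{\rm out}$. The functions in $H_{\rm in}$ extend inwards, and those in $H_{\rm out}$ extend outwards and vanish at infinity. We look for $\varphi\in H_{\rm out}$ and $\eta\in H_{\rm in}$ with
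\begin{equation}\label{weld}
p_1(z+\varphi(z))=\eta(z)\sqrt{1+b^2/\eta(z)^2}\qquad\text{in }\mathcal N .
\end{equation}
For $b=0$ a solution is $\varphi=0$, $\eta=p_1$. The linearization there is $(\dot\varphi,\dot\eta)\mapsto p_1'(\dot\varphi-\dot\eta/p_1')$, which is invertible since $p_1'$ is invertible in $H_{\rm in}$. By the implicit function theorem, \eqref{weld} has a solution for small $b$, and $(\varphi,\eta)\to(0,p_1)$ as $b\to0$.

The symmetric matrix $T=\exp\big(-\frac i2\arctan(b/\eta)\sigma_1\big)$ satisfies $\Lambda=-i\eta\sqrt{1+b^2/\eta^2}\;T\sigma_3T^{-1}$ in $\mathcal N$. By \eqref{diag} and \eqref{weld}, the matrix $Z_b(z)=Z(z+\varphi(z))T(z)^{-1}$ obeys
\[
\pa Z_b=A_{U_1}(z+\varphi)Z_b-Z_b\Lambda .
\]
Moreover, $J=Z_bZ^{-1}\to\1$ in $\A_h$ as $b\to0$, uniformly in $\mathcal N$. Apply Proposition \ref{rhp} and put $B=G^{\rm in}Z$. In $\mathcal N$ we have $B=GZ_b$, and therefore
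\[
(\pa B+B\Lambda)B^{-1}=(\pa G)G^{-1}+GA_{U_1}(z+\varphi)G^{-1}.
\]
The left side is holomorphic for $|z-\xi|<3$. The right side is holomorphic for $|z-\xi|>2$ and equals $A_{U_1}(z)+i[\sigma_3,G_1]+O(1/z)$ at infinity. By Liouville's theorem and symmetry, both sides equal $A_U(z)$ with $U=U_1+2i(G_1)_{12}$. This is \eqref{red}. As $U\to U_1$ in $\A_h$ when $b\to0$, any small $b>0$ will do.
\end{proof}

\begin{proof}[Proof of Lemma \ref{control}]
Fix a function in $L^2(I)$, and let $\mathcal C$ be the closure of its images under all chains of even length with every pole equal to $w$. We shall prove that $\mathcal C=L^2(I)$.

This implies the lemma. Indeed, the result of a step depends continuously on the potential, the pole and the direction at $0$. So $\mathcal K$ is a union of finitely many compact sets, each of which is taken into $\mathcal B$ by one list of directions of even length. Adding pairs of steps that cancel, we make all the lists equally long. Continuity and compactness then give $\rho$.

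Suppose that $\mathcal C\ne L^2(I)$. By Proposition \ref{near} there are $\phi\in\mathcal C$ and $\gamma\ne0$ such that $\phi$ is a point of $\mathcal C$ nearest to $\phi+\gamma$. Translate $I$ to $[0,l]$. Let $f(x,z)$ solve $f_x=A_\phi f$ with $f(0,z)=(1,0)^t$.

\medskip\noindent{\it Curves in $\mathcal C$.}
For $m\ge1$ and small $c\in\C$ define, in an annulus around $w$,
\[
J=\1+\frac c{(z-w)^m}\begin{pmatrix}-f_1f_2&f_1^2\\-f_2^2&f_1f_2\end{pmatrix},
\]
and extend $J$ by symmetry. The matrix on the right is nilpotent, so $\det J=1$. Also $J_x=[A_\phi,J]$. Let $G$ be given by Proposition \ref{rhp} with $\mathfrak A=H^1(I)$. The expression $(G_x+GA_\phi)G^{-1}$ does not change when $G$ is replaced by $G^{\rm in}$, so it is entire in $z$. As in the previous proof, it equals $A_{\phi_c}$, where
\begin{equation}\label{var}
\phi_c=\phi+2i(G_1)_{12}=\phi-2i\big(cr_1+\overline{cr_2}\big)+O(|c|^2),\qquad r_j=\operatorname*{res}_{z=w}\frac{f_j^2}{(z-w)^m}.
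\end{equation}

We claim that $\phi_c\in\mathcal C$. Since $G=G^{\rm in}J^{-1}$, the matrix $g=(z-w)^m(z-\bar w)^mG$ is a monic symmetric polynomial of degree $2m$. It satisfies
\[
g_x=A_{\phi_c}g-gA_\phi,\qquad\det g=(z-w)^{2m}(z-\bar w)^{2m}.
\]
Take a nonzero solution at $z=w$ that is annihilated by $g(w)$ at one point, and hence at all points. Let $D$ be its Darboux matrix. Then $g(w)\Pi=0$ and, by symmetry, $g(\bar w)(\1-\Pi)=0$. So $gD^{-1}$ is a polynomial of the same kind, of degree one less, which links the transform of $\phi$ to $\phi_c$. After $2m$ such divisions we reach the matrix $\1$. Thus $\phi_c$ is obtained from $\phi$ by $2m$ steps with pole $w$. By continuity such chains preserve $\mathcal C$, and the claim follows.

\medskip\noindent{\it The first variation.}
The distance $\|\phi+\gamma-\phi_c\|$ is minimal at $c=0$. By \eqref{var}, this gives $\int_0^l(\bar\gamma r_1-\gamma r_2)dx=0$ for every $m$. These integrals are the Taylor coefficients at $w$ of an entire function, and so
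\begin{equation}\label{orth}
\int_0^l\big(\bar\gamma f_1^2-\gamma f_2^2\big)dx=0\qquad\text{for all }z\in\C .
\end{equation}

It remains to prove the completeness of the squared eigenfunctions on an interval (compare \cite{Ka}). Picard iteration gives
\[
f(x,z)=e^{-izx}\binom10+\int_{-x}^xK(x,y)e^{-izy}dy,\qquad\sup_x\|K(x,\cdot)\|_{L^2}<\infty ,
\]
because the kernel of the $j$-th iterate has $L^2$ norm at most $\|\phi\|_{L^2}\|\phi\|_{L^1}^{j-1}/(j-1)!$. Squaring, we get
\[
f_1^2=e^{-2izx}+\int_{-x}^xK_1(x,y)e^{-2izy}dy,\qquad f_2^2=\int_{-x}^xK_2(x,y)e^{-2izy}dy ,
\]
with square integrable kernels $K_1,K_2$. By \eqref{orth} and the injectivity of the Fourier transform,
\[
\bar\gamma(y)=-\int_y^l\big(\bar\gamma(x)K_1(x,y)-\gamma(x)K_2(x,y)\big)dx\qquad\text{for almost every }y\in(0,l).
\]
Hence $|\gamma(y)|^2\le k(y)\int_y^l|\gamma|^2$ for some $k\in L^1$. Gronwall's inequality gives $\gamma=0$, a contradiction.
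\end{proof}

\end{document}
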